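\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\LL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cQ{\mathcal{Q}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\bt{\mathbf{t}}
\def\bc{\mathbf{c}}
\def\ba{\mathbf{a}}
\def\bz{\mathbf{z}}
\def\res{\mathrm{res}}
\DeclareMathOperator{\rank}{rank}
\allowdisplaybreaks

\title{Tur\'an densities of linear systems and Ramsey properties of the integers}
\author{Claude}
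\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu(n,\LL,r)$ be the size of the largest subset of $\{1,\dots,n\}$ that has an $r$-colouring with no monochromatic solution to a system $\LL$ of homogeneous linear equations. We prove that $\mu(n,\LL,r)/n$ converges, for every system and every $r$. The case of one equation and one colour answers a question of Ruzsa from 1995. Further:
\begin{itemize}
\item The limit is the supremum of the densities of elementary constructions, in which the colour of $x$ depends only on its residue to a fixed modulus and on which of finitely many intervals contains it.
\item Up to a small error, every colouring of $\{1,\dots,n\}$ has the same densities of any given linear patterns as a construction of this kind of bounded size. We assume neither translation invariance nor finite complexity.
\item It follows that the Ramsey multiplicity of every linear system converges, and that the resilience and enumeration theorems of Hancock, Staden and Treglown for the integers hold with a constant independent of $n$.
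\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Every Tur\'an problem for uniform hypergraphs has a limiting density. Indeed, the averaging argument of Katona, Nemetz and Simonovits~\cite{kns} shows that the extremal density can only decrease as the number of vertices grows. This argument has no counterpart for linear equations in $[n]:=\{1,\dots,n\}$. Unless the equations are translation invariant, a subinterval of $[n]$ does not resemble a smaller instance of the problem, and the dilates of a smaller instance cover $[n]$ very unevenly.

The difference is visible in the work of Hancock, Staden and Treglown~\cite{hst}, who used containers to study Ramsey properties of hypergraphs and of the integers side by side. For hypergraphs, their resilience and enumeration theorems are governed by a single number, the $r$-coloured Tur\'an density $\pi(H_1,\dots,H_r)$. For the integers, the same role is played by an extremal ratio that depends on $n$.

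The aim of this paper is to show that Tur\'an densities exist in the integers too, for all systems of homogeneous linear equations, and to identify constructions that approach them. We describe the extremal problem and our main result in Section~\ref{sec:ext}, and its consequences for random sets in Section~\ref{sec:res}. In Section~\ref{sec:count} we state the general approximation theorem from which everything else follows.

\subsection{The largest sets without a Ramsey property}\label{sec:ext}

\subsubsection{The extremal problem}
Let $A$ be an integer matrix with $k$ columns. We write $\LL=\LL(A)$ for the system $Ax=0$, and $d(A):=k-\rank(A)$ for the dimension of its solution space $V(A)\subseteq\Q^k$. We call $A$ \emph{positive} if $\LL$ has a solution in $\N^k$, and \emph{irredundant} if it has such a solution with distinct entries. A positive matrix has \emph{finite complexity} if no two of the coordinates $x_1,\dots,x_k$ are proportional as functions on $V(A)$. For irredundant matrices of full rank this is the property $(*)$ of~\cite{hst}.

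Given systems $\LL_i=\LL(A_i)$ for $i\in[r]$, a set $X\subseteq\N$ is \emph{$(\LL_1,\dots,\LL_r)$-free} if it has an $r$-colouring in which, for each $i$, colour $i$ contains no solution to $\LL_i$ with distinct entries. Otherwise $X$ is \emph{$(\LL_1,\dots,\LL_r)$-Rado}. Let $\mu(n,\LL_1,\dots,\LL_r)$ be the largest size of such a free subset of $[n]$. Define $\mu^*(n,\LL_1,\dots,\LL_r)$ in the same way, but forbidding solutions with repeated entries as well. If all the systems equal $\LL$, we write $\mu(n,\LL,r)$ and $\mu^*(n,\LL,r)$.

These functions are known asymptotically only in special cases. For $x+y=z$ their study goes back to Abbott and Wang~\cite{aw}, and Hu~\cite{hu} showed that $\mu^*(n,\LL,2)=n-\lfloor n/5\rfloor$, which is attained by a union of residue classes. For $x+y=kz$ with $k\ge4$ and one colour, the extremal density is attained by a union of three intervals~\cite{bhkls}. For a general equation, Ruzsa~\cite{ruzsa} asked whether $\mu^*(n,\LL,1)/n$ has a limit at all.

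\subsubsection{Earlier convergence results}
Most work on Ruzsa's question concerns its analogue in cyclic groups of prime order. Croot~\cite{croot} showed that the minimum density of three-term progressions in subsets of $\Z_p$ of a given density converges as $p\to\infty$. Candela and Sisask~\cite{cs1} proved that the maximum density of a subset of $\Z_p$ avoiding given equations in at least three variables converges. They later treated systems of finite complexity in $\Z_p$, using periodic nilsequences~\cite{cs2}. An interval differs from $\Z_p$ in that a set can exploit both the size of its elements and their residues to small moduli.

At the other extreme, when $d(A)=1$ the problem is multiplicative, and Graham, Witsenhausen and Spencer~\cite{gws} expressed the limit as an infinite series. We know of no published answer to Ruzsa's question for a general equation in $[n]$, although the Fourier-analytic methods of~\cite{cs1} are close to that case.

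\subsubsection{New convergence result}
The following constructions combine residue classes with intervals.

\begin{definition}
An \emph{$m$-cell} is an element of $\cQ_m:=[m]\times\Z_m$. For $z=(i,u)\in\cQ_m$ and $n\in\N$, let
$$z[n]:=\{x\in[n]:\lceil mx/n\rceil=i\text{ and }x\equiv u \bmod m\}.$$
An \emph{$m$-template} with colour set $C$ is a map $T:\cQ_m\to C$. Its \emph{blow-up} $T[n]$ is the colouring of $[n]$ that gives colour $T(z)$ to every element of $z[n]$.
\end{definition}

For the extremal problem we take $C=\{0,1,\dots,r\}$ and regard colour $0$ as unused. The \emph{density} of $T$ is then the proportion of cells with a non-zero colour. We say that $T$ \emph{avoids} $(\LL_1,\dots,\LL_r)$ if, for all $n\in\N$ and $i\in[r]$, colour $i$ of $T[n]$ contains no solution to $\LL_i$. Let $\pi(\LL_1,\dots,\LL_r)$ be the supremum of the densities of all templates that avoid $(\LL_1,\dots,\LL_r)$.

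\begin{theorem}[Existence of Tur\'an densities]\label{main}
For all $r\in\N$ and all integer matrices $A_1,\dots,A_r$,
$$\lim_{n\to\infty}\frac{\mu^*(n,\LL_1,\dots,\LL_r)}{n}=\pi(\LL_1,\dots,\LL_r).$$
If every $A_i$ is irredundant, then $\mu(n,\LL_1,\dots,\LL_r)/n$ converges to the same limit.
\end{theorem}

If some $A_i$ is not irredundant then $\mu(n,\LL_1,\dots,\LL_r)=n$, so the ratio converges in every case. The proof is unchanged if each colour has to avoid finitely many systems. We stress that Theorem~\ref{main} does not evaluate the limit. For instance, it shows that the problem of Abbott and Wang has a limiting density for every $r$, but it does not say which templates are best.

\subsection{Resilience and enumeration}\label{sec:res}
Let $[n]_p$ be the random set containing each element of $[n]$ independently with probability $p$. For a set $X$ and a property $\mathcal P$, let $\res(X,\mathcal P)$ be the least number of elements whose deletion destroys $\mathcal P$. For an irredundant matrix $A$ of full rank and finite complexity, put
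$$m(A):=\max_{W\subseteq[k],\,|W|\ge2}\frac{|W|-1}{|W|-1+\rank(A_{\overline W})-\rank(A)},$$
where $A_{\overline W}$ consists of the columns outside $W$.

\begin{theorem}[\cite{hst}, Theorems 4.1 and 4.2]\label{hstthm}
Let $A_1,\dots,A_r$ be irredundant matrices of full rank and finite complexity with $m(A_1)\ge\dots\ge m(A_r)$, and write $\mu_n:=\mu(n,\LL_1,\dots,\LL_r)$. For each $\delta>0$ there is $K>0$ such that, if $p>Kn^{-1/m(A_1)}$, then with probability tending to $1$,
$$\left|\frac{\res([n]_p,(\LL_1,\dots,\LL_r)\text{-Rado})}{|[n]_p|}-\Big(1-\frac{\mu_n}{n}\Big)\right|\le\delta.$$
Moreover, $[n]$ has $2^{\mu_n+o(n)}$ subsets that are $(\LL_1,\dots,\LL_r)$-free.
\end{theorem}

Together with Theorem~\ref{main}, this immediately gives a law of large numbers for the resilience, as in the hypergraph setting.

\begin{corollary}\label{rescor}
Let $A_1,\dots,A_r$ be as in Theorem~\ref{hstthm} and write $\pi:=\pi(\LL_1,\dots,\LL_r)$. If $pn^{1/m(A_1)}\to\infty$, then
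$$\frac{\res([n]_p,(\LL_1,\dots,\LL_r)\text{-Rado})}{|[n]_p|}\longrightarrow 1-\pi\quad\text{in probability}.$$
Moreover, $[n]$ has $2^{(\pi+o(1))n}$ subsets that are $(\LL_1,\dots,\LL_r)$-free.
\end{corollary}

\subsection{Counting patterns in colourings}\label{sec:count}
For a colouring $\chi:[n]\to C$, a positive matrix $A$ with $k$ columns and $\bc\in C^k$, define the \emph{pattern density}
$$t(\chi;A,\bc):=n^{-d(A)}\,\big|\{x\in[n]^k:Ax=0\text{ and }\chi(x_j)=c_j\text{ for all }j\in[k]\}\big|.$$
For a template $T$, let $t(T;A,\bc):=\lim_{n\to\infty}t(T[n];A,\bc)$. This limit exists by a lattice point count (see Section~\ref{sec:not}). Our general result says that templates of bounded size account for all pattern densities.

\begin{theorem}[Template theorem]\label{template}
Let $\cA$ be a finite set of positive matrices, let $C$ be a finite set and let $\eps>0$. There exist $m,n_0\in\N$ such that, for every $n\ge n_0$ and every $\chi:[n]\to C$, some $m$-template $T$ satisfies
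$$|t(\chi;A,\bc)-t(T;A,\bc)|\le\eps\quad\text{for all $A\in\cA$ and all $\bc$.}$$
\end{theorem}

Note that $T[n]$ need not be close to $\chi$ in any norm. Only the statistics agree. This is what allows a template to stand in for the Bohr sets and nilsequences of the arithmetic regularity lemma~\cite{gtreg}.

One application concerns Ramsey multiplicities. Let $M(n,\LL,r)$ be the least number of monochromatic solutions to $\LL$ in an $r$-colouring of $[n]$. Bounds on this quantity for three-term progressions were given in~\cite{prs}, for example.

\begin{corollary}\label{mult}
Let $\cA$ and $C$ be as in Theorem~\ref{template}. As $n\to\infty$, the set of all vectors $(t(\chi;A,\bc))_{A,\bc}$ with $\chi:[n]\to C$ converges in the Hausdorff metric to the closure of the set of such vectors of templates. In particular, $M(n,\LL(A),r)/n^{d(A)}$ converges for every positive matrix $A$ and every $r\in\N$.
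\end{corollary}

The overall plan of the proof is the one used for $\Z_p$ in~\cite{croot,cs1,cs2}: approximate a colouring by a structured object, realise that object at another scale, and apply a removal lemma. Two further difficulties arise here.

First, the counting lemma in the corrected version of~\cite{gtreg} requires a `flag' condition, which general systems do not satisfy. We avoid it by making each coefficient of a nilsequence irrational inside its own subspace. This idea is due to Altman~\cite{altman}, and we prove the version that we need. Second, systems with proportional coordinates are not controlled by any Gowers norm. We reduce them to systems of finite complexity by enlarging the set of colours, using the multiplicative decomposition of~\cite{gws}.

In Section~\ref{sec:nil} we replace nilsequences by templates. Theorem~\ref{template} is proved in Section~\ref{sec:temp}, and the applications are given in Section~\ref{sec:app}.

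\section{Notation}\label{sec:not}
We write $\N=\{1,2,\dots\}$, use $\E$ for averages, and let $\|\theta\|$ be the distance from $\theta\in\R$ to the nearest integer. For a positive matrix $A$ with $d:=d(A)$ and functions $f_1,\dots,f_k:[n]\to\R$, put
$$t_A(f_1,\dots,f_k):=n^{-d}\sum_{x\in[n]^k,\ Ax=0}f_1(x_1)\cdots f_k(x_k).$$
No coordinate vanishes identically on $V(A)$, and any linearly independent set of coordinates extends to $d$ coordinates that determine a solution. This gives the following bounds.

\begin{fact}\label{basic}
There are at most $n^d$ solutions in $[n]^k$, and at most $n^{d-1}$ with a prescribed value of $x_j$. If $A$ has finite complexity, there are at most $n^{d-2}$ with prescribed values of two different coordinates.
\end{fact}

Let $\Delta\subseteq\R^C$ be the simplex of probability vectors, and identify each colour with a vertex of $\Delta$. A \emph{fractional colouring} is a map $f:[n]\to\Delta$, with coordinates $f_c$. A \emph{fractional template} is a map $\cQ_m\to\Delta$, and has blow-ups as before. If $m$ divides $m'$, then each $m'$-cell lies in a unique $m$-cell, so every $m$-template is also an $m'$-template with the same blow-ups.

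Given a finite set $\cA$ of positive matrices and $q\in\N$, the \emph{profile} $\bt(f)$ of a fractional colouring $f$ of $[n]$ is the vector with entries
\begin{equation}\label{profile}
t_A\big(f_{c_1}1_{z_1[n]},\dots,f_{c_k}1_{z_k[n]}\big)\qquad(A\in\cA,\ \bc\in C^k,\ \bz\in\cQ_q^k).
\end{equation}
Here $k$ is the number of columns of $A$, and $\cA$, $C$ and $q$ will be clear from the context. We compare profiles in the norm $\|\cdot\|_\infty$. By Fact~\ref{basic}, changing every $f_c(x)$ by at most $\delta$ changes~\eqref{profile} by at most $k\delta$.

A \emph{parametrisation} of $A$ is a group isomorphism $\psi=(\psi_1,\dots,\psi_k)$ from $\Z^d$ to $V(A)\cap\Z^k$, extended linearly to $\R^d$. Given $\mathbf y\in\cQ_m^k$, the solutions with $x_j\in y_j[n]$ for all $j$ correspond under $\psi$ to the points of certain cosets of $m\Z^d$ in the $n$-fold dilate of a fixed bounded convex set. So their number is $(\omega_A(\mathbf y)+o(1))n^d$ for some constant $\omega_A(\mathbf y)$. Hence $\bt(T):=\lim_{n\to\infty}\bt(T[n])$ exists for every fractional template $T$.

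We will use the removal lemma of Kr\'al', Serra and Vena~\cite{ksv} and of Shapira~\cite{shapira}.

\begin{theorem}[\cite{ksv,shapira}]\label{removal}
For every positive matrix $A$ and $\eps>0$ there is $\delta>0$ such that the following holds for all large $n$. If $X\subseteq[n]$ contains at most $\delta n^{d(A)}$ solutions to $Ax=0$, then there is $Y\subseteq X$ with $|Y|\le\eps n$ such that $X\setminus Y$ contains no solution.
\end{theorem}

\section{Templates for nilsequences}\label{sec:nil}

\subsection{Nilmanifolds}
A \emph{nilmanifold} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice, that is, a discrete cocompact subgroup. Each nilmanifold carries a fixed Riemannian metric and its invariant probability measure. Let $\fg$ be the Lie algebra of $G$, with lower central series $\fg=\fg_1\supseteq\dots\supseteq\fg_{s+1}=0$.

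The $\Q$-span of $\log\Gamma$ is a rational form of $\fg$, which is unchanged on passing to a subgroup of finite index in $\Gamma$. We call its elements \emph{rational}. A subspace is rational if it is spanned by rational vectors, and a linear functional on such a subspace is rational if it takes rational values on rational vectors. We need the following standard facts (see~\cite[Chapter 5]{cg}).
\begin{itemize}
\item[(N1)] Each $\fg_i$ is rational. If $\fh$ is a rational subalgebra and $H=\exp\fh$, then $H\cap\Gamma$ is a lattice in $H$.
\item[(N2)] If $\Lambda$ is the additive group generated by finitely many rational vectors, then $\Gamma$ has finite index in the group generated by $\Gamma$ and $\exp\Lambda$.
\end{itemize}

A \emph{polynomial} in $G$ is a map $h:\Z\to G$ of the form
$$h(x)=\exp\big(a_1x+a_2x^2+\dots+a_sx^s\big),\qquad a_i\in\fg_i,$$
and the $a_i$ are its \emph{coefficients}. Since $[\fg_i,\fg_j]\subseteq\fg_{i+j}$, the Baker--Campbell--Hausdorff formula shows that the polynomials form a group under pointwise multiplication.

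We use the equidistribution theorem of Green and Tao~\cite[Theorem 8.6]{gtorb} in the following form. All side lengths are equal here, so the statement is valid as explained in the erratum to~\cite{gtorb}.

\begin{theorem}[\cite{gtorb}]\label{gt}
Let $H/\Gamma_H$ be a nilmanifold with Lie algebra $\fh$, let $d,s\in\N$ and $\delta>0$, and let $\phi:H/\Gamma_H\to\R$ be continuous. There are $K>0$ and a finite set $\mathcal E$ of non-trivial continuous homomorphisms $\eta:H\to\R$ with $\eta(\Gamma_H)\subseteq\Z$ such that the following holds. Suppose that $p:\Z^d\to\fh$ is a polynomial of degree at most $s$ and
$$\Big|\E_{w\in[M]^d}\,\phi\big(\exp(p(w))\Gamma_H\big)-\int\phi\,\Big|>\delta.$$
Then for some $\eta\in\mathcal E$, writing $\eta(\exp p(w))=\sum_\alpha\beta_\alpha\binom{w}{\alpha}$, we have $\|\beta_\alpha\|\le KM^{-|\alpha|}$ for every multi-index $\alpha\ne0$.
\end{theorem}

(To obtain this from~\cite{gtorb}, approximate $\phi$ by a Lipschitz function, and use the filtration whose $i$th term, for $i\geq1$, is the $\lceil i/s\rceil$th term of the lower central series of $H$.)

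\subsection{Irrational polynomials}
For the rest of this section we fix $G/\Gamma$ and work with sequences indexed by $\nu\in\N$.

\begin{definition}
Let $S=(S_1,\dots,S_s)$, where each $S_i$ is a rational subspace of $\fg_i$. Let $n_\nu\to\infty$, and let $h_\nu$ be polynomials with coefficients $a_{i,\nu}$. The sequence $(h_\nu,n_\nu)$ is \emph{$S$-irrational} if, for each $i\in[s]$, we have $a_{i,\nu}\in S_i$ for all $\nu$ and
$$n_\nu^{\,i}\,\|\xi(a_{i,\nu})\|\to\infty\quad\text{for every non-zero rational functional $\xi$ on $S_i$.}$$
\end{definition}

The next two lemmas are qualitative versions of results of Altman~\cite{altman}.

\begin{lemma}\label{factor}
Let $n_\nu\to\infty$ and let $g_\nu$ be polynomials. After passing to a subsequence we can write $g_\nu=e_\nu h_\nu\gamma_\nu$, where $(h_\nu,n_\nu)$ is $S$-irrational for some $S$, and
\begin{itemize}
\item[(i)] $e_\nu(x)$ is a product of a fixed number of factors $\exp(\theta_\nu(x/n_\nu)^iw)$, with $(\theta_\nu)$ a bounded real sequence;
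\item[(ii)] $\gamma_\nu(x)$ is a product of a fixed number of factors $\exp(b_\nu x^iw)$, with $b_\nu\in\Z$.
\end{itemize}
In each factor, $i\in[s]$ and the rational vector $w\in\fg_i$ do not depend on $\nu$.
\end{lemma}

\begin{proof}
Consider all ways to choose a subsequence, a factorisation satisfying (i) and (ii), and rational subspaces $S_i\subseteq\fg_i$ containing the coefficients $a_{i,\nu}$ of $h_\nu$. One choice is $h_\nu=g_\nu$ and $S_i=\fg_i$. Take a choice for which $(\dim S_1,\dots,\dim S_s)$ is lexicographically least.

Suppose that $(h_\nu,n_\nu)$ is not $S$-irrational. Then there are $i\in[s]$ and a non-zero rational functional $\xi$ on $S_i$ such that, along a subsequence, $\xi(a_{i,\nu})=b_\nu+\theta_\nu n_\nu^{-i}$ with $b_\nu\in\Z$ and $\theta_\nu$ bounded. Choose a rational $w\in S_i$ with $\xi(w)=1$, and put
$$h'_\nu(x):=\exp\big(-\theta_\nu(x/n_\nu)^iw\big)\,h_\nu(x)\,\exp\big(-b_\nu x^iw\big).$$
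Every commutator term in the Baker--Campbell--Hausdorff expansion of $\log h'_\nu(x)$ is divisible by $x^{i+1}$. So $h'_\nu$ has the same first $i-1$ coefficients as $h_\nu$, and its $i$th coefficient is $a_{i,\nu}-\xi(a_{i,\nu})w\in\ker\xi$. Absorbing the inverses of the two new factors into $e_\nu$ and $\gamma_\nu$, we obtain a valid choice with subspaces $(S_1,\dots,S_{i-1},\ker\xi,\fg_{i+1},\dots,\fg_s)$. This contradicts minimality.
\end{proof}

\begin{lemma}\label{equi}
Let $\Gamma_0$ have finite index in $\Gamma$, let $S$ be as above and let $\psi:\Z^d\to\Z^k$ be linear. There is a probability measure $\lambda$ on $(G/\Gamma_0)^k$, depending only on these data, with the following property. Suppose that $(h_\nu,n_\nu)$ is $S$-irrational, $P\in\N$, $y_\nu\in\Z^d$ and $\liminf M_\nu/n_\nu>0$. Then, for $w$ uniform in $[M_\nu]^d$, the distribution of
$$\big(h_\nu(\psi_j(y_\nu+Pw))\Gamma_0\big)_{j\in[k]}$$
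converges weakly to $\lambda$.
\end{lemma}

\begin{proof}
Write $\psi(y)^i:=(\psi_1(y)^i,\dots,\psi_k(y)^i)=\sum_{|\alpha|=i}v_\alpha y^\alpha$, where $v_\alpha\in\Z^k$. Let $W_i\subseteq\R^k$ be the span of the $v_\alpha$ with $|\alpha|=i$. Identify $\fg^k$ with $\fg\otimes\R^k$, and let $\fh$ be the Lie subalgebra generated by the spaces $S_i\otimes W_i$ for $i\in[s]$. It is rational, so by (N1) the group $H:=\exp\fh$ has the lattice $\Gamma_H:=H\cap\Gamma_0^k$. Let $\lambda$ be the image in $(G/\Gamma_0)^k$ of the invariant measure on $H/\Gamma_H$. The points in the statement are the images of $\exp(p_\nu(w))\Gamma_H$, where
$$p_\nu(w):=\sum_{i=1}^s a_{i,\nu}\otimes\psi(y_\nu+Pw)^i\in\fh.$$

Suppose that these points do not equidistribute in $H/\Gamma_H$. Then, along a subsequence, the conclusion of Theorem~\ref{gt} holds with a fixed $K$ and a fixed $\eta$. The map $\eta':=\eta\circ\exp$ is a non-zero rational functional on $\fh$ that vanishes on $[\fh,\fh]$. So it does not vanish on all the generating spaces. Let $i$ be the largest index such that $\eta'$ is non-zero on $S_i\otimes W_i$, and choose $\alpha$ with $|\alpha|=i$ such that
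$$\xi(a):=\alpha!\,P^i\,\eta'(a\otimes v_\alpha)$$
is a non-zero functional on $S_i$. This functional is rational.

By the choice of $i$, the polynomial $\eta'(p_\nu(w))$ has degree at most $i$, and its homogeneous part of degree $i$ is $P^i\eta'(a_{i,\nu}\otimes\psi(w)^i)$. Its coefficient of $\binom w\alpha$ is therefore $\xi(a_{i,\nu})$. Thus $\|\xi(a_{i,\nu})\|\le KM_\nu^{-i}=O(n_\nu^{-i})$, contradicting $S$-irrationality.
\end{proof}

\subsection{From nilsequences to templates}
Fix a finite set $\cA$ of positive matrices, a colour set $C$ and $q\in\N$. A \emph{model} $\Phi$ consists of a multiple $P$ of $q$, a subgroup $\Gamma_0$ of finite index in $\Gamma$, and continuous maps
$$\Phi_z:[0,1]\times\Z_P\times G/\Gamma_0\to\Delta\qquad(z\in\cQ_q).$$
For a polynomial $h$ and $n\in\N$, define a fractional colouring of $[n]$ by
$$\Phi^{h,n}(x):=\Phi_z\big(x/n,\ x\bmod P,\ h(x)\Gamma_0\big)\quad\text{for }x\in z[n].$$

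\begin{lemma}\label{counting}
For every model $\Phi$ and every $S$ there is a vector $\tau(\Phi,S)$ such that $\bt(\Phi^{h_\nu,n_\nu})\to\tau(\Phi,S)$ for all $S$-irrational sequences $(h_\nu,n_\nu)$.
\end{lemma}

\begin{proof}
Fix an entry $(A,\bc,\bz)$ of the profile, with $z_j=(i_j,u_j)$. Let $\psi$ be a parametrisation of $A$, and let $\lambda$ be given by Lemma~\ref{equi}. Put
\begin{align*}
B&:=\{\theta\in\R^d:(i_j-1)/q<\psi_j(\theta)\le i_j/q\text{ for all }j\},\\
U&:=\{u\in\Z_P^d:\psi_j(u)\equiv u_j\bmod q\text{ for all }j\}.
\end{align*}
The set $B$ is bounded and convex. For $u\in U$, the function
$$\phi_u(\theta,v):=\prod_{j=1}^k\Phi_{z_j}\big(\psi_j(\theta),\psi_j(u),v_j\big)_{c_j}$$
is uniformly continuous on $B\times(G/\Gamma_0)^k$ and takes values in $[0,1]$. The entry in question equals
$$n_\nu^{-d}\sum_{u\in U}\ \sum_{\substack{y\in\Z^d\cap n_\nu B\\ y\equiv u\bmod P}}\phi_u\Big(y/n_\nu,\ \big(h_\nu(\psi_j(y))\Gamma_0\big)_{j\in[k]}\Big).$$

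Tile $\R^d$ by half-open cubes of side $\kappa>0$. Discard the cubes that meet the boundary of $B$, and on each cube inside $B$ replace the first argument of $\phi_u$ by the centre of the cube. The limit superior of the resulting error, as $\nu\to\infty$, tends to zero with $\kappa$. Up to $O(n_\nu^{d-1})$ points, the $y\equiv u\bmod P$ with $y/n_\nu$ in a given cube form a set $y_\nu+P[M_\nu]^d$ with $M_\nu=\lfloor\kappa n_\nu/P\rfloor$. Apply Lemma~\ref{equi} to each of these sets, and then let $\kappa\to0$. This shows that the entry converges to
$$P^{-d}\sum_{u\in U}\int_B\int\phi_u(\theta,v)\,d\lambda(v)\,d\theta,$$
which does not depend on the sequence $(h_\nu,n_\nu)$.
\end{proof}

Call $f:[n]\to\Delta$ an \emph{$L$-nilcolouring} on $G/\Gamma$ if there are $a\in\fg$ and $L$-Lipschitz maps $F_z:G/\Gamma\to\Delta$, for $z\in\cQ_q$, such that $f(x)=F_z(\exp(xa)\Gamma)$ whenever $x\in z[n]$.

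\begin{proposition}\label{periodic}
Let $L>0$ and $n_\nu\to\infty$, and let $f_\nu$ be an $L$-nilcolouring of $[n_\nu]$ on $G/\Gamma$. Then along a subsequence $\bt(f_\nu)$ converges to a vector that is also a limit of profiles of fractional templates.
\end{proposition}

\begin{proof}
Write $f_\nu(x)=F_{z,\nu}(g_\nu(x)\Gamma)$ for $x\in z[n_\nu]$, where $g_\nu(x)=\exp(xa_\nu)$. Apply Lemma~\ref{factor} to obtain $g_\nu=e_\nu h_\nu\gamma_\nu$ and $S$. We first show that $f_\nu$ is uniformly close to $\Phi^{h_\nu,n_\nu}$ for a fixed model $\Phi$.

By the Arzel\`a--Ascoli theorem we may assume that each $F_{z,\nu}$ converges uniformly to some $F_z$. We may also assume that the bounded sequences in Lemma~\ref{factor}(i) converge. Then $e_\nu(x)e(x/n_\nu)^{-1}$ tends to the identity uniformly in $x\in[n_\nu]$, for some continuous $e:[0,1]\to G$.

Let $\Gamma'$ be generated by $\Gamma$ and the finitely many elements $\exp(w)$ from Lemma~\ref{factor}(ii). By (N2), $\Gamma$ contains a normal subgroup $\Gamma_0$ of $\Gamma'$ of finite index. Let $P:=q\,|\Gamma'/\Gamma_0|$. Each factor of $\gamma_\nu(x)$ has the form $\exp(w)^{b_\nu x^i}$, so the image of $\gamma_\nu(x)$ in the finite group $\Gamma'/\Gamma_0$ depends only on $x\bmod P$. Passing to a further subsequence, we obtain a fixed map $\gamma:\Z_P\to\Gamma'$ with $\gamma_\nu(x)\Gamma=\gamma(x\bmod P)\Gamma$ for all $x$ and $\nu$. Define
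$$\Phi_z(\theta,u,y\Gamma_0):=F_z\big(e(\theta)\,y\,\gamma(u)\Gamma\big).$$
This is well defined because $\gamma(u)^{-1}\Gamma_0\gamma(u)=\Gamma_0\subseteq\Gamma$. As $G/\Gamma$ is compact, $f_\nu-\Phi^{h_\nu,n_\nu}$ tends to zero uniformly. So Lemma~\ref{counting} gives $\bt(f_\nu)\to\tau(\Phi,S)$.

It remains to approximate $\tau(\Phi,S)$ by templates. For each $i\in[s]$ choose $a_i^*\in S_i$ such that $\xi(a_i^*)\notin\Z$ for every non-zero rational functional $\xi$ on $S_i$. This is possible since only countably many affine hyperplanes are excluded. Choose rational vectors $a^*_{i,\nu}\in S_i$ converging to $a_i^*$, and let $h^*_\nu$ be the polynomial with these coefficients. Then $\|\xi(a_{i,\nu}^*)\|\to\|\xi(a_i^*)\|>0$ for each such $\xi$. Hence $(h_\nu^*,N_\nu)$ is $S$-irrational for \emph{every} sequence $N_\nu\to\infty$.

We claim that $x\mapsto h^*_\nu(x)\Gamma_0$ is periodic for each $\nu$. By the Baker--Campbell--Hausdorff formula,
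$$\log\big(h^*_\nu(x)^{-1}h^*_\nu(x+y)\big)=y\,p(x,y)$$
for a polynomial $p$ whose coefficients are rational vectors. Let $\Lambda$ be the additive group that they generate. By (N2) applied to $\Gamma_0$, there is $P_\nu\in\N$ with $\exp(P_\nu v)=\exp(v)^{P_\nu}\in\Gamma_0$ for all $v\in\Lambda$. So $P_\nu$ is a period, as claimed.

Let $m$ be a multiple of $PP_\nu$. Define a fractional $m$-template by
$$T_\nu(i,u):=\Phi_z\big(i/m,\ u\bmod P,\ h_\nu^*(u)\Gamma_0\big),$$
where $z$ is the $q$-cell containing $(i,u)$. If $m$ is large enough then, by uniform continuity, $T_\nu[N]$ differs from $\Phi^{h^*_\nu,N}$ by at most $1/\nu$ at every point, for all $N$. Finally choose $N_\nu\ge\nu$ with $\|\bt(T_\nu[N_\nu])-\bt(T_\nu)\|_\infty\le1/\nu$. Then $\bt(T_\nu)-\bt(\Phi^{h^*_\nu,N_\nu})\to0$, and Lemma~\ref{counting} gives $\bt(T_\nu)\to\tau(\Phi,S)$.
\end{proof}

\section{The template theorem}\label{sec:temp}

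\subsection{Approximating a colouring by a nilcolouring}
For $f:\Z_p\to\R$, the Gowers norm is defined by
$$\|f\|_{U^{s+1}(\Z_p)}^{2^{s+1}}:=\E_{x\in\Z_p,\,h\in\Z_p^{s+1}}\prod_{\omega\in\{0,1\}^{s+1}}f(x+\omega\cdot h).$$
For $f:[n]\to\R$, extend $f$ by zero to $\Z_p$ for any $p\ge2^{s+1}n$, and put $\|f\|_{U^{s+1}[n]}:=\|f\|_{U^{s+1}(\Z_p)}/\|1_{[n]}\|_{U^{s+1}(\Z_p)}$. We need the inverse theorem of Green, Tao and Ziegler.

\begin{theorem}[\cite{gtz}]\label{inverse}
For all $s\in\N$ and $\delta>0$ there are a finite set of nilmanifolds and $L,\eta>0$ such that the following holds. If $f:[n]\to[-1,1]$ and $\|f\|_{U^{s+1}[n]}\ge\delta$, then there are a nilmanifold $G/\Gamma$ in this set, $g\in G$, $y\in G/\Gamma$ and an $L$-Lipschitz function $F:G/\Gamma\to\mathbb C$ bounded by $1$, such that $|\E_{x\in[n]}f(x)\overline{F(g^xy)}|\ge\eta$.
\end{theorem}

After adjusting $L$ and $\eta$, we may make three simplifications. By taking a product, we may assume that there is just one nilmanifold. By taking a real or imaginary part and changing sign, we may assume that $F$ is real and that the average is at least $\eta$. We may also assume that $y=\Gamma$. Indeed, $y=y_0\Gamma$ with $y_0$ in a fixed compact set, and $g^xy=y_0(y_0^{-1}gy_0)^x\Gamma$.

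We also use the generalised von Neumann inequality (see~\cite{gtlin} or~\cite[Section 2]{gw}). It states that if $p$ is prime, $\psi_1,\dots,\psi_k$ are non-zero, pairwise non-proportional linear forms on $\Z_p^d$, and $s\ge k$, then all functions $f_j:\Z_p\to[-1,1]$ satisfy
$$\Big|\E_{y\in\Z_p^d}\prod_{j=1}^kf_j(\psi_j(y))\Big|\le\min_j\|f_j\|_{U^{s+1}(\Z_p)}.$$
Let $A$ have finite complexity, and take a prime $p\in(Kn,2Kn]$, where $K$ is large in terms of $A$ and $s$. A parametrisation of $A$ then reduces modulo $p$ to forms as above, which parametrise the solutions modulo $p$. Also, every solution modulo $p$ that lies in $[n]^k$ is an integer solution. So for all $f_j:[n]\to[-1,1]$,
\begin{equation}\label{gvn}
|t_A(f_1,\dots,f_k)|\le(2K)^d\min_j\|f_j\|_{U^{s+1}[n]}.
\end{equation}

The next lemma is a weak regularity lemma. Its proof is the boosting argument of Trevisan, Tulsiani and Vadhan~\cite{ttv}.

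\begin{lemma}\label{weakreg}
Let $\cA$ be a finite set of matrices of finite complexity, let $C$ be finite, and let $q\in\N$ and $\eps>0$. There are a nilmanifold $G/\Gamma$ and $L>0$ such that, for every $n$ and every $\chi:[n]\to C$, some $L$-nilcolouring $f$ on $G/\Gamma$ satisfies $\|\bt(\chi)-\bt(f)\|_\infty\le\eps$.
\end{lemma}

\begin{proof}
Start with a constant map $f:[n]\to\Delta$. Suppose that $\|\bt(\chi)-\bt(f)\|_\infty>\eps$. Telescope the difference of the offending entries~\eqref{profile}, and apply~\eqref{gvn} and Theorem~\ref{inverse}. This gives $c\in C$, $z\in\cQ_q$ and a function $\phi(x)=F(\exp(xa)\Gamma_1)$ such that
$$\E_{x\in[n]}\big(\chi_c(x)-f_c(x)\big)1_{z[n]}(x)\phi(x)\ge\eta.$$
Here $F:G_1/\Gamma_1\to[-1,1]$ is $L_1$-Lipschitz, and $G_1/\Gamma_1$, $L_1$ and $\eta\in(0,1)$ depend only on $\cA$ and $\eps$.

Add $\eta1_{z[n]}\phi$ to the coordinate $f_c$. This decreases $\E_x|\chi(x)-f(x)|^2$ by at least $2\eta^2-\eta^2=\eta^2$, where $|\cdot|$ is the Euclidean norm. Then replace each $f(x)$ by its nearest point in $\Delta$. This projection is $1$-Lipschitz and fixes $\chi(x)$, so it does not increase $|\chi(x)-f(x)|$.

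The quantity $\E_x|\chi(x)-f(x)|^2$ is initially at most $2$, so the process stops after at most $J:=\lceil2/\eta^2\rceil$ steps. The final $f$ is a $JL_1$-nilcolouring on $(G_1/\Gamma_1)^J$ with the product metric.
\end{proof}

\subsection{Systems of finite complexity}
We first round fractional templates.

\begin{lemma}\label{round}
Let $\cA$, $C$, $q$ and $\eps$ be as in Lemma~\ref{weakreg}. For every fractional template $T$ there is a template $T'$ with $\|\bt(T)-\bt(T')\|_\infty\le\eps$.
\end{lemma}

\begin{proof}
View $T$ as an $m$-template, where $m$ is a large multiple of $q$. Choose the colours $T'(y)$, for $y\in\cQ_m$, independently with distributions $T(y)$. The entry $(A,\bc,\bz)$ of $\bt(T')$ is
\begin{equation}\label{multilinear}
\sum_{\mathbf y}\omega_A(\mathbf y)\prod_{j=1}^k1[T'(y_j)=c_j],
\end{equation}
where the sum is over those $\mathbf y\in\cQ_m^k$ for which each $y_j$ lies in $z_j$. The same entry of $\bt(T)$ is obtained by replacing each indicator with its expectation.

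Each $m$-cell has $n/m^2+O(1)$ elements of $[n]$. So by Fact~\ref{basic} the weights $\omega_A(\mathbf y)$ sum to at most $1$. They sum to at most $m^{-2}$ if one entry of $\mathbf y$ is prescribed, and to at most $m^{-4}$ if two are. Hence the tuples with a repeated cell have total weight at most $k^2m^{-2}$, and the expectation of~\eqref{multilinear} is within $k^2m^{-2}$ of the entry of $\bt(T)$. Terms that share no cell are independent, so the variance of~\eqref{multilinear} is at most $k^2m^{-2}$. The number of entries does not depend on $m$, and the lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proposition}\label{finite}
Let $\cA$, $C$, $q$ and $\eps$ be as in Lemma~\ref{weakreg}. There are $m,n_0\in\N$ such that, for every $n\ge n_0$ and every $\chi:[n]\to C$, some $m$-template $T$ satisfies $\|\bt(\chi)-\bt(T)\|_\infty\le\eps$.
\end{proposition}

\begin{proof}
Suppose not. Then for each $\nu\in\N$ there are $n_\nu\ge\nu$ and $\chi_\nu:[n_\nu]\to C$ whose profile is at distance more than $\eps$ from that of every $\nu!$-template. By Lemma~\ref{weakreg} there are $L$-nilcolourings $f_\nu$, with $L$ and the nilmanifold independent of $\nu$, such that $\|\bt(\chi_\nu)-\bt(f_\nu)\|_\infty\le\eps/3$. By Proposition~\ref{periodic} there is a fractional template $T$ with $\|\bt(f_\nu)-\bt(T)\|_\infty\le\eps/3$ for infinitely many $\nu$. By Lemma~\ref{round} there is a template $T'$ with $\|\bt(T)-\bt(T')\|_\infty\le\eps/3$. But $T'$ is a $\nu!$-template for all large $\nu$, a contradiction.
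\end{proof}

\subsection{Arbitrary systems}
To deal with proportional coordinates, we record the colours of many multiples of an integer as a single new colour.

\begin{proof}[Proof of Theorem~\ref{template}]
For each $A\in\cA$, choose a set $I\subseteq[k]$ containing one index from each class of coordinates that are proportional on $V(A)$. Thus $x_j=\lambda_jx_{\iota(j)}$ on $V(A)$, where $\iota(j)\in I$ and $\lambda_j$ is a positive rational. Let $\mathcal P$ be the finite set of primes that divide the numerator or denominator of some $\lambda_j$, for some $A\in\cA$.

Call a positive integer \emph{smooth} if all its prime factors lie in $\mathcal P$, and \emph{rough} if none does. Each $x\in\N$ is uniquely a product $ab$ of its smooth part $a$ and its rough part $b$. Let $k_0$ be the largest number of columns of a matrix in $\cA$. The reciprocals of the smooth numbers have a finite sum. So there is a finite set $B$ of smooth numbers such that the reciprocals of the remaining ones sum to at most $\eps/(3k_0)$. For every $n$, at most $\eps n/(3k_0)$ elements of $[n]$ have smooth part outside $B$. Put
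$$q:=\prod_{p\in\mathcal P}p\cdot\prod_{a\in B}a.$$
Say that $\sigma:[n]\to C^B$ \emph{encodes} $\chi:[n]\to C$ if $\sigma(b)_a=\chi(ab)$ whenever $b$ is rough, $a\in B$ and $ab\le n$. Clearly every $\chi$ is encoded by some $\sigma$.

Fix $A\in\cA$. Call $\ba\in B^k$ \emph{compatible} if $a_j=\lambda_ja_{\iota(j)}$ for all $j$. For such $\ba$, let $A_\ba$ be an integer matrix, with columns indexed by $I$, whose solution space is
$$\{(x_i/a_i)_{i\in I}:x\in V(A)\}.$$
This matrix is positive, has finite complexity and satisfies $d(A_\ba)=d(A)$. Let $\cA'$ be the finite set of all these matrices, as $A$ and $\ba$ vary.

In a solution $x\in\N^k$ to $Ax=0$, the entries $x_j$ and $x_{\iota(j)}$ have the same rough part. So if all the smooth parts lie in $B$, they form a compatible tuple $\ba$. Taking rough parts gives a bijection from the solutions in $[n]^k$ with smooth parts $\ba$ to the solutions $b\in[n]^I$ of $A_\ba b=0$ such that
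\begin{equation}\label{conds}
\text{every $b_i$ is rough,}\qquad\text{and}\qquad b_{\iota(j)}\le n/a_j\quad\text{for all }j\in[k].
\end{equation}
Whether~\eqref{conds} holds is determined by the $q$-cells containing the $b_i$, in a way that does not depend on $n$. Indeed, every prime in $\mathcal P$ divides $q$, and for $a\in B$ we have $b\le n/a$ if and only if $\lceil qb/n\rceil\le q/a$. Moreover, if $\sigma$ encodes $\chi$, then $\chi(x_j)=\sigma(b_{\iota(j)})_{a_j}$.

From now on, profiles are taken with respect to $\cA'$, $C^B$ and $q$. By the last paragraph, for each $A\in\cA$ and $\bc$, the contribution to $t(\chi;A,\bc)$ of the solutions with all smooth parts in $B$ is a sum $\Sigma_{A,\bc}(\bt(\sigma))$ of entries of $\bt(\sigma)$. The list of entries does not depend on $n$, $\chi$ or $\sigma$. By Fact~\ref{basic} the other solutions contribute at most $\eps/3$. Thus
\begin{equation}\label{encode}
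\big|t(\chi;A,\bc)-\Sigma_{A,\bc}(\bt(\sigma))\big|\le\eps/3\quad\text{whenever $\sigma$ encodes $\chi$.}
\end{equation}
Let $J\ge1$ bound the number of terms in each of these sums. Apply Proposition~\ref{finite} to $\cA'$, $C^B$, $q$ and $\eps/(3J)$ to obtain $m$ and $n_0$. We show that the theorem holds with $mq$ and $n_0$.

Let $n\ge n_0$ and $\chi:[n]\to C$. Choose $\sigma$ encoding $\chi$, and an $m$-template $T$ with $\|\bt(\sigma)-\bt(T)\|_\infty\le\eps/(3J)$. Fix $c_0\in C$. For $N\in\N$ and $x\in[N]$ with smooth part $a$ and rough part $b$, define
$$\chi_N(x):=\begin{cases}T[N](b)_a&\text{if }a\in B,\\ c_0&\text{otherwise.}\end{cases}$$
Then $T[N]$ encodes $\chi_N$. The residue of $x$ modulo $mq$ determines whether $a\in B$, and if so it determines $a$ and $b\bmod m$. Also
$$\lceil mb/N\rceil=\big\lceil\,\lceil mqx/N\rceil/(aq)\,\big\rceil.$$
Hence $\chi_N=T'[N]$ for an $mq$-template $T'$ that does not depend on $N$. Applying~\eqref{encode} to $\chi_N$ and letting $N\to\infty$ gives $|t(T';A,\bc)-\Sigma_{A,\bc}(\bt(T))|\le\eps/3$. Together with~\eqref{encode} for $\chi$ and the choice of $T$, this yields $|t(\chi;A,\bc)-t(T';A,\bc)|\le\eps$, as required.
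\end{proof}

\section{Applications of the template theorem}\label{sec:app}

\subsection{A removal lemma for templates}
Theorem~\ref{template} provides templates with few monochromatic solutions, whereas Theorem~\ref{main} asks for templates with none. For $X\subseteq\cQ_m$, write $X[n]:=\bigcup_{z\in X}z[n]$, and let $t_A(X)$ be the limit of $n^{-d(A)}$ times the number of solutions in $X[n]$.

\begin{lemma}\label{clean}
For every positive matrix $A$ and $\eps>0$ there is $\delta>0$ such that the following holds. Suppose that $X\subseteq\cQ_m$ and $t_A(X)<\delta$. Then there is a multiple $m'$ of $m$ such that, viewing $X$ as a subset of $\cQ_{m'}$, one can delete at most $\eps m'^2$ cells to obtain a set $X'$ for which $X'[n]$ contains no solution to $Ax=0$ for any $n$.
\end{lemma}

\begin{proof}
Fix a solution $v\in\N^k$. Let $R:=\max_jv_j$ and $\kappa:=1/(2kR)$. Let $\delta$ be given by Theorem~\ref{removal} with $\kappa\eps/6$ in place of $\eps$. Fix an integer $\ell\ge4/\eps$ and put $m':=\ell m$.

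Call $\mathbf y\in\cQ_{m'}^k$ \emph{realisable} if, for some $n$, there is a solution $x$ with $x_j\in y_j[n]$ for all $j$. As there are finitely many tuples, there is $n_1$ such that each realisable tuple is realised with some $n\le n_1$. Choose $N\ge2m'^2n_1$ large enough that Theorem~\ref{removal} applies to $X[N]$. We obtain $Y\subseteq X[N]$ with $|Y|\le\kappa\eps N/6$ such that every solution in $X[N]$ has an entry in $Y$.

Let $X'$ consist of the $m'$-cells $(i,u)\in X$ such that
\begin{itemize}
\item[(a)] $i\not\equiv0,1\bmod\ell$, so that $(i-1,u)$ and $(i+1,u)$ are also cells of $X$;
\item[(b)] the three sets $(i-1,u)[N]$, $(i,u)[N]$ and $(i+1,u)[N]$ together contain fewer than $\kappa N/m'^2$ elements of $Y$.
\end{itemize}
At most $2m'^2/\ell\le\eps m'^2/2$ cells fail (a). At most $3|Y|m'^2/(\kappa N)\le\eps m'^2/2$ further cells fail (b). So at most $\eps m'^2$ cells are deleted.

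Suppose that some $X'[n]$ contains a solution $x$, with $x_j\in(i_j,u_j)[n]$ for each $j$. We may assume that $n\le n_1$. Choose $\lambda\in\N$ with $\lambda\equiv1\bmod m'$ and $|\lambda-N/n|\le m'$. Then
$$\Big|\frac{\lambda x_j}{N}-\frac{x_j}{n}\Big|\le\frac{m'n}{N}\le\frac1{2m'}.$$
Consider the solutions $\lambda x+m'hv$, where $h$ is an integer with $0\le h\le N/(2Rm'^2)$. The $j$th entry of each is congruent to $u_j$ modulo $m'$ and lies within $N/m'$ of $Nx_j/n$. So it belongs to one of the three sets in (b) for the cell $(i_j,u_j)$. In particular, all these solutions lie in $X[N]$.

For fixed $j$, different values of $h$ give different $j$th entries. So by (b), fewer than $k\kappa N/m'^2=N/(2Rm'^2)$ of these solutions have an entry in $Y$. But there are more than $N/(2Rm'^2)$ of them, contradicting the choice of $Y$.
\end{proof}

\subsection{The size of the largest $(\LL_1,\dots,\LL_r)$-free set}

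\begin{proof}[Proof of Theorem~\ref{main}]
Write $\pi:=\pi(\LL_1,\dots,\LL_r)$ and $\mu_n^*:=\mu^*(n,\LL_1,\dots,\LL_r)$. If some $A_i$ is not positive, then we may give every integer colour $i$, so $\mu^*_n=n$ and $\pi=1$. Assume therefore that every $A_i$ is positive. Let $\mu_n:=\mu(n,\LL_1,\dots,\LL_r)$ if every $A_i$ is irredundant, and $\mu_n:=\mu_n^*$ otherwise. In both cases $\mu_n\ge\mu_n^*$.

If a template $T$ of density $\rho$ avoids $(\LL_1,\dots,\LL_r)$, then $T[n]$ shows that $\mu_n^*\ge\rho n-O(1)$. Hence $\liminf\mu^*_n/n\ge\pi$. It remains to show that $\overline\pi:=\limsup\mu_n/n$ is at most $\pi$.

Let $\eps>0$, and choose $0<\delta\le\eps$ so that the conclusion of Lemma~\ref{clean} holds with $\eps/r$ for each of $A_1,\dots,A_r$. Take a large $n$ with $\mu_n\ge(\overline\pi-\eps)n$. Let $\chi:[n]\to\{0,1,\dots,r\}$ be an optimal colouring, with colour $0$ on the unused integers. If $A_i$ is irredundant, its solutions with a repeated entry lie in finitely many proper subspaces of $V(A_i)$, so there are $O(n^{d(A_i)-1})$ of them in $[n]^{k_i}$, where $k_i$ is the number of columns of $A_i$. Since $n$ is large, in either case we have
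$$t(\chi;A_i,(i,\dots,i))<\delta/2\quad\text{for all }i\in[r].$$

Apply Theorem~\ref{template}, with error $\delta/2$, to $A_1,\dots,A_r$ together with the $1\times1$ zero matrix. The pattern densities of this last matrix are the densities of the colour classes. We obtain a template $T$ of density at least $\overline\pi-2\eps$ such that $t_{A_i}(T^{-1}(i))<\delta$ for each $i\in[r]$.

Now apply Lemma~\ref{clean} to each $T^{-1}(i)$, pass to a common multiple of the resulting values of $m'$, and give colour $0$ to all deleted cells. The template obtained avoids $(\LL_1,\dots,\LL_r)$ and has density at least $\overline\pi-3\eps$. As $\eps$ was arbitrary, $\overline\pi\le\pi$.
\end{proof}

\subsection{Ramsey multiplicities}

\begin{proof}[Proof of Corollary~\ref{mult}]
Let $\mathcal D_n$ be the set of vectors of pattern densities of colourings of $[n]$, and let $\mathcal D$ be the closure of the set of such vectors of templates. Let $\eps>0$. By Theorem~\ref{template}, for large $n$ every point of $\mathcal D_n$ is within $\eps$ of $\mathcal D$. Conversely, $\mathcal D$ is compact, so there are finitely many templates whose vectors come within $\eps/2$ of every point of $\mathcal D$. For large $n$, the blow-ups of these templates show that every point of $\mathcal D$ is within $\eps$ of $\mathcal D_n$. So $\mathcal D_n\to\mathcal D$.

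It follows that the minimum of any continuous function on $\mathcal D_n$ converges to its minimum on $\mathcal D$. The last assertion is the case $C=[r]$ and $\cA=\{A\}$, with the function $\sum_{i\in[r]}t(\,\cdot\,;A,(i,\dots,i))$.
\end{proof}

\subsection{Open problems}
Our proof uses compactness, and so gives no rate of convergence. It would be interesting to obtain one, perhaps using the quantitative inverse theorem of Leng, Sah and Sawhney~\cite{lss}.

\begin{question}
How large must $m$ and $n_0$ be in Theorem~\ref{template}, in terms of $\eps$?
\end{question}

The density of a template is rational, but a supremum of such densities need not be. In the problem of Abbott and Wang a single template is optimal for $r\le2$, by Hu's theorem and the trivial case $r=1$.

\begin{question}
Let $\LL$ be $x+y=z$. Is the supremum defining $\pi(\LL,\dots,\LL)$ attained for every number of colours? Is there a system of finite complexity whose Tur\'an density is irrational?
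\end{question}

\end{document}
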